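# Arnold's diffusion conjecture for analytic quasi-convex Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be a quasi-convex integrable Hamiltonian with $n\ge3$ degrees of freedom. We prove that for a generic real-analytic $f$, and every sufficiently small $\varepsilon>0$, the system $h+\varepsilon f$ has an orbit whose action visits finitely many prescribed open subsets of a connected energy level. The same holds in smooth classes and for time-periodic systems. Without convexity, we prove generic drift over a distance independent of $\varepsilon$.

## 1. Introduction

Consider
$$H(\theta,I)=h(I)+\varepsilon f(\theta,I),\qquad \theta\in\mathbb T^n,\quad I\in\mathcal U\subset\mathbb R^n,\quad n\ge3 .$$
Arnold [A64, A94] conjectured that, for generic analytic $H$ and sufficiently small $\varepsilon$, orbits join any given neighbourhoods of two tori $I=I'$ and $I=I''$ in a connected level set of $h$. We prove this for every quasi-convex $h$.

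Let $h$ be $C^{20}$ on the open set $\mathcal U$, and put $\omega=\nabla h$. Let $\mathcal S$ be a connected open subset of $\{h=0\}$ on which $\omega\ne0$. We call $h$ *quasi-convex* on $\mathcal S$ if $h''(I)$ is positive definite on $\omega(I)^\perp$ for all $I\in\mathcal S$.

A separable Fréchet space $\mathcal F$ of real functions on $\mathbb T^n\times\mathcal U$ is *admissible* if:

- it embeds continuously in $C^{20}_{\rm loc}$;
- it contains all trigonometric polynomials in $\theta$ whose coefficients are polynomials in $I$;
- its elements with finitely many harmonics in $\theta$ are dense in it.

The main example, for bounded $\mathcal U$, is the Banach space of real functions that are holomorphic on a fixed complex $\sigma$-neighbourhood of $\mathbb T^n\times\mathcal U$ and continuous on its closure. The spaces $C^r$, $20\le r\le\infty$, are also admissible. We include the *time-periodic case* $h=H_0(I_1,\dots,I_{n-1})+I_n$, in which all perturbations and polynomials are independent of $I_n$.

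**Theorem A.** *Let $h$ be quasi-convex on $\mathcal S$ and let $\mathcal F$ be admissible.*

1. *There is a residual set of $f\in\mathcal F$ with the following property. For any open sets $B_1,\dots,B_m$ meeting $\mathcal S$, there is $\varepsilon_0>0$ such that, for **every** $0<\varepsilon<\varepsilon_0$, the system $h+\varepsilon f$ has an orbit of energy $0$ whose action visits $B_1,\dots,B_m$ in this order.*
2. *Given $B_1,\dots,B_m$, there are an open dense set $\mathcal V\subset\mathcal F$ and a lower semicontinuous $\varepsilon_0:\mathcal V\to(0,1]$ such that an open dense subset of $\{\varepsilon f: f\in\mathcal V,\ 0<\varepsilon<\varepsilon_0(f)\}$ consists of perturbations with such an orbit.*

**Theorem B.** *Assume only that $h''(I)$ is nondegenerate on $\omega(I)^\perp$ at one point of $\mathcal S$. For $f$ in a residual subset of an admissible $\mathcal F$, there are $\ell,\varepsilon_0>0$ such that, for every $0<\varepsilon<\varepsilon_0$, some orbit of $h+\varepsilon f$ satisfies $\sup_t|I(t)-I(0)|>\ell$.*

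### Previous results

Part 2 of Theorem A is Mather's "cusp-residual" formulation [M04]. For convex $h$ in smooth classes, the case $n=3$ is due to Cheng [Ch], Kaloshin–Zhang [KZ20], and Marco and Gidea [Mar, GM]. For all $n$, Bernard–Kaloshin–Zhang [BKZ] obtained drift over a distance $\ell(f)$. Kaloshin–Zhang [KZ14] outlined a diffusion path in all dimensions and stated the time-periodic $C^r$ version of part 2 as a conjecture. Cheng–Xue [CX] proved cusp-residual diffusion for all $n$ in $C^r$, $7\le r\le\infty$. These results give a residual set of values of $\varepsilon$.

In the analytic class, genericity was known when the hyperbolic structure is already present in the unperturbed system [GT, CL, DZ]. Gelfreich and Turaev [GT] note that their transversality hypothesis seems to fail for perturbations of $h(I)$. Fayad, Paradela, Saprykina and Seara [FPSS] recently constructed particular analytic perturbations of integrable systems that diffuse.

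To my knowledge, three things here are new:

- genericity in the analytic class, even for $n=3$;
- diffusion for every small $\varepsilon$, even in $C^r$;
- generic drift for all isoenergetically nondegenerate $h$, without convexity.

I do not prove the global statement for non-convex $h$, and I give no time estimates. The number $20$ is not optimized.

### Method

Drift along a normally hyperbolic cylinder can be stopped only by an invariant circle. We show that such a circle forces *four* homoclinic orbits to satisfy a finite system with two more equations than unknowns. The extra equations are identities between their actions. Excluding this system requires only that a derivative be onto, and that condition survives the approximation of bump functions by analytic ones. No estimate of the exponentially small splitting is needed (§3).

We then build a chain of cylinders. After truncating $f$, only finitely many resonances have to be crossed. One construction, valid in all dimensions, crosses them and turns the corners of the path (§§4–5).

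Several ideas are borrowed:

- letting the path depend on $f$, from [KZ14];
- the use of Birkhoff's theorem and recurrence, from [Mo, GT, GM, GLS];
- approximating bump functions inside a transversality argument, from [BT, GT, DZ];
- in §4, Arnold's perturbation vanishing on the hyperbolic manifold [A64], the separatrix map [Tr], an anti-integrable limit as in [Bo], and generic nondegeneracy of minimizers in families as in [CZ].

## 2. Preliminaries

We use the following known results.

**(NH)** [Fe, HPS]. Consider a compact normally hyperbolic invariant manifold of a diffeomorphism, along which derivatives grow at most polynomially. It persists under $C^{13}$-small perturbations vanishing near its boundary, together with its local stable and unstable manifolds and their strong fibrations. These objects are $C^{10}$ and vary continuously in $C^{10}$. The manifold contains every orbit that stays in a fixed neighbourhood, and the local stable manifold contains every forward half-orbit that does.

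**(Inclination)** [Sa, GLS]. Let a disc of complementary dimension cross the stable manifold transversally, in the strong fibre of $p$. Its $l$-th image contains a disc whose $C^1$ distance to the local strong unstable fibre of the $l$-th image of $p$ tends to $0$.

**(KAM)** [He]. An area-preserving annulus map that is $C^{10}$-close to an integrable twist map has, near each unperturbed circle, uncountably many invariant $C^1$ circles on which it is minimal.

**(Birkhoff)** [M84]. Let an open annulus be invariant under an area-preserving twist map, contain one end, and avoid a neighbourhood of the other. Then its frontier is a Lipschitz graph.

**(Sard)** [Ba]. The critical values of a $C^{1,1}$ function on a surface have measure zero.

**(CP)** [CP]. The static classes of an autonomous Tonelli Lagrangian on a closed manifold are connected. If there are finitely many, any two are joined by a chain of semistatic orbits.

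### Transitive sets

From now on $H=h+F$, and we work in $\{H=0\}$. A *torus* means an invariant, $C^1$-embedded, $\pi_1$-injective two-torus on which the flow is minimal.

An open forward-invariant set $O$ *reaches* a torus if every neighbourhood of the torus contains a forward half-orbit lying in $O$. A set $\mathcal R$ is *transitive* if every such $O$ that reaches one torus in $\mathcal R$ reaches all but countably many of them. Subsets of transitive sets are transitive. So is the union of two transitive sets that share uncountably many tori.

**Lemma 1.** *If a transitive set contains uncountably many tori over each $B_j$, then some orbit visits $B_1,\dots,B_m$ in order.*

*Proof.* Let $O_j$ be the set of points whose past has visited $B_1,\dots,B_j$ in order. It is open and forward invariant, and $O_0$ reaches every torus. If $O_{j-1}$ reaches a torus over $B_j$, so does $O_j$. By transitivity $O_j$ then reaches a torus over $B_{j+1}$. Hence $O_m\neq\emptyset$. ∎

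### Negligible sets

Call $\mathcal B\subset\mathcal F$ *negligible* if $\{f:\varepsilon f\in\mathcal B\text{ for some }\varepsilon>0\}$ is meagre. Countable unions of negligible sets are negligible.

**Lemma 2.** *Let $\mathcal E$ be a separable Fréchet space. Let $\Psi(F,u)\in\mathbb R^N$ be continuous on an open subset of $\mathcal E\times\mathbb R^M$, with a continuous derivative in each fixed direction. Call a zero regular if these derivatives span $\mathbb R^N$ there. The set of $F$ having a regular zero is meagre if $N\ge M+1$, and negligible if $N\ge M+2$.*

*Proof.* Cover the regular zeros by countably many closed sets $C\times K$, with $K$ compact, on each of which the derivative along $E\times\mathbb R^M$ is onto for some finite-dimensional $E\subset\mathcal E$.

Fix a compact interval of positive values of $\varepsilon$. The set of $f$ for which some $(\varepsilon f,u)\in C\times K$ is a zero is closed. Its intersection with a coset of $E$ lies in the projection of a $C^1$ manifold of dimension $\dim E+1+M-N$. If $N\ge M+2$, it therefore has empty interior. For the first assertion, fix $\varepsilon=1$. ∎

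In our applications the derivative is continuous in the direction for the $C^{20}_{\rm loc}$ topology, in which $\mathcal F$ is dense. So **regularity may be checked with smooth bump functions**.

## 3. The local theorem

### 3.1 Statement

Put $d=n-1$. On $\mathbb T^d\times\mathbb R^d$ let $G(\vartheta,y)=\frac12Qy\cdot y-U(\vartheta)$, with $Q$ invertible and $U\in C^{20}$. Transversality of connecting orbits of an autonomous system is always meant within the energy level. A *model* is one of the following.

**Type I.** Write $\vartheta=(\varphi,x)$ and $y=(J,y')$, with $\varphi$ and $J$ scalar. The potential is $U(x)$, and $Q$ is nondegenerate on $\{J=0\}$. The system in $(x,y')$ at $J=0$ has a hyperbolic equilibrium with a transverse homoclinic orbit. Completing the square gives invariant circles $c_J$, whose frequency is a nonzero constant times $J$.

**Type II.** $G$ has a noncontractible hyperbolic periodic orbit $c_0$ with a transverse homoclinic orbit. Put $J=G-G(c_0)$. The period of the continuation $c_J$ has nonzero derivative in $J$. We write $\varphi$ for the angle along these orbits.

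In both cases put $\mathcal T_0=c_0\times\mathbb T$.

A *chart* consists of two changes of variables. The first is a unimodular linear change, after which we write $\theta=(\vartheta,t)$ and $I=(\bar I,I_n)$. The second is a substitution
$$\bar I=\bar I_*+\mu\,(y+\partial_\vartheta\chi(\vartheta,t))$$
near a point $I_*$ where $\partial_{I_n}H>0$. We solve $H=0$ for $I_n$ and use $t$ as time. The chart has *size less than $\eta$* for $F$ if the resulting Hamiltonian is
$$\mathsf H=\alpha y_1+\mu\,\big(G+R(\vartheta,y,t)\big),\qquad 0<\mu<\eta,\qquad \|R\|_{C^{15}(|y|\le1/\eta)}<\eta ,$$
where $|\alpha|\le1$, and $\alpha=0$ in type II. For a given chart this is an open condition on $F$.

**Theorem 3.** *Fix a model.*

(a) *Any given neighbourhood of $\mathcal T_0$ contains uncountably many tori, in every chart of small enough size.*

(b) *There is a neighbourhood $\mathcal R$ of $\mathcal T_0$ which, in every chart of small enough size, is transitive for $F$ outside a negligible set.*

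(c) *Suppose two type II models have the same $G$, and their orbits $c_0$ are joined in both directions by transverse heteroclinic orbits. Then the two neighbourhoods can be chosen so that (b) holds for their union.*

### 3.2 The cylinder

Fix a small $r>0$, and then take $\eta$ small. Multiply $R$ by a function of $J$ equal to $1$ for $|J|\le6r$ and to $0$ for $|J|\ge7r$. All orbits used below stay in $|J|<6r$, where nothing has changed.

Let $P$ be the time-one map and $\Phi=P^{\lfloor1/\mu\rfloor}$. As $\eta\to0$, the map $\Phi$ approaches, in $C^{13}$, the time-one map of $G$ followed by a rotation of $\varphi$. The flow for $0\le t\le1$ approaches the rotation by $\alpha t$. These rotations are trivial in type II.

By (NH), the annulus $\bigcup_{|J|\le8r}c_J$ continues to a $\Phi$-invariant annulus $A$. By uniqueness it is $P$-invariant. Let $\Lambda$ be its suspension, with invariant manifolds $W^{u,s}$ and projections $\pi^{u,s}:W^{u,s}\to\Lambda$ along the strong fibres.

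On compact pieces these objects are $C^{10}$-close to those of the model times $\mathbb T$. In particular, $J\circ\pi^{u,s}-J$ is $C^1$-small. Applying (NH) with finitely many parameters as extra variables shows that they depend on $F$ as Lemma 2 requires.

The map $\Phi|_A$ preserves area and is close to an integrable twist map. By area preservation, each KAM circle meets its image under $P$, so by minimality it is $P$-invariant. Suspending these circles proves (a).

The Lipschitz constants of all invariant graphs tend to $0$ with $\eta$. Indeed, for each fixed $l$, the maps $\Phi^{\pm l}$ preserve the order on such a graph and are close to shears of size comparable to $l$.

Let $\Lambda'\subset\Lambda$ be the open region between two KAM tori near $J=\pm5r$. Take $\mathcal R\subset\{|J|<r\}$ inside the neighbourhood given by (NH). A torus in $\mathcal R$ lies in $\Lambda'$ and meets $A$ in essential circles permuted by $P$. By area preservation there is only one circle, and by Birkhoff's theorem it is a graph.

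Given an open forward-invariant set $O$, let $X$ be the set of $p\in\Lambda'$ such that $O$ meets the local strong stable fibre of some point of the forward orbit of $p$. This set is open and invariant. Recurrent points are dense in $X$, so the inclination lemma gives:

$$\text{If }p\in\overline X\cap\Lambda',\text{ compact discs in the strong unstable fibre of }p\text{ are }C^1\text{ limits of discs in }O.\tag{1}$$

We use this only for discs whose past stays where $R$ is unchanged.

If $O$ reaches a torus $\mathcal T\subset\mathcal R$, then $\overline X$ meets $\mathcal T$ by (NH), and contains it by minimality. The converse holds when $\mathcal T$ is a limit of tori from both sides, because these confine nearby orbits in $\Lambda$. The tori are disjoint ordered graphs, so this covers all but countably many of them.

### 3.3 Homoclinic data

On the model homoclinic orbit choose a point where some $\dot\vartheta_i\ne0$. In type I take $\vartheta_i$ among the variables $x$. Let $(z,w)$ be the conjugate pairs other than $(\vartheta_i,y_i)$ and, in type I, other than $(\varphi,J)$. Put $a=(\varphi,t)$ in type I and $a=t$ in type II.

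Let $\Sigma\subset\{\vartheta_i=\text{const}\}$ be the section on which $a$ is arbitrary and the other variables are near those of the chosen point. Its coordinates are $(a,z,J,w,y_i)$ in type I and $(a,z,J,w)$ in type II. The function $\mathsf H$ is strictly monotone in $y_i$ in type I, and strictly increasing in $J$ in type II.

By transversality, an affine symplectic change of $(z,w)$ makes the traces of the model's invariant manifolds tangent to $w=\pm z$ at the origin. Choose $r\ll r_1\ll1$. The corresponding pieces $W^{u,s}_\Sigma\subset\Sigma$ are graphs over $(a,z,J)$, for $|z|\le r_1$ and $|J|\le4r$, with $\partial_zw$ close to $\pm\mathrm{Id}$. They have dimension $d+1$ and codimension $d-1$.

Put $\Gamma=W^u_\Sigma\cap W^s_\Sigma$. An orbit through $\Gamma$ follows the model homoclinic orbit, so it crosses $\Sigma$ only once.

Denote universal covers by tildes, and lift $\pi^{u,s}$ so that they preserve $t\in\mathbb R$. The orbit space of $\tilde\Lambda$ is $\tilde A$, on which the deck group $\mathbb Z^2$ therefore acts. Let $b^{u,s}(\zeta)\in\tilde A$ be the orbit of $\pi^{u,s}\zeta$. The maps $b^u$ and $b^s$ are submersions. As in the model, a deck transformation of $\tilde\Sigma$ acts on both through the same element of $\mathbb Z^2$.

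Let $\lambda=y\,d\vartheta-\mathsf H\,dt$. Define $S^{u}(\zeta)$ by integrating $\lambda$ from $b^u(\zeta)$ along its orbit to $\pi^u\zeta$, and then along the fibre to $\zeta$. Define $S^s$ in the same way. The kernel of $d\lambda|_{W^{u,s}}$ contains the flow direction. It also contains the fibre directions, by invariance and the difference of rates (compare [DLS]). Hence
$$\lambda=(b^{u,s})^*\lambda+dS^{u,s}\quad\text{on }\tilde W^{u,s}_\Sigma.\tag{2}$$
The *action* of $\zeta\in\tilde\Gamma$ is $\mathcal A(\zeta)=S^u(\zeta)-S^s(\zeta)$. For $k\in\mathbb Z^2$ and $b\in\tilde A$, let $\sigma_k(b)$ be the integral of $\lambda$ along the orbit from $(kb,0)$ to the image of $(b,0)$ under the deck transformation $k$.

**Lemma 4.** *For $F$ outside a negligible set, the following hold.*

(G1) *Every $P$-invariant graph in $|J|<3r$ has irrational rotation number.*

(G2) *No four points $\zeta_1,\dots,\zeta_4\in\tilde\Gamma$ with distinct images in $\Gamma$ satisfy any of the following conditions. Here $b^{u,s}_i$ and $\mathcal A_i$ denote values at $\zeta_i$.*

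- (a) *$b_i^s=k_ib_i^u$ for some $k_i\in\mathbb Z^2$, and the four numbers $\mathcal A_i+\sigma_{k_i}(b^u_i)$ are in arithmetic progression.*
- (b) *For some $k\in\mathbb Z^2$ and for $i=1,3$,*
$$b^u_{i+1}=kb^u_i,\qquad b^s_{i+1}=kb^s_i,\qquad \mathcal A_{i+1}-\mathcal A_i=\sigma_k(b^u_i)-\sigma_k(b^s_i).$$
- (c) *The model has type I, the four points $b^u_i$ coincide, and all $t(\zeta_i)$ are rational.*

*Proof of* (G2). Fix the integers or rationals involved. The unknowns are four points of $\tilde W^u_\Sigma$, so $M=4(d+1)$. Extend $b^s$ and $S^s$ to $\tilde\Sigma$ as functions of $(a,z,J)$. Membership in $\tilde W^s_\Sigma$ gives $4(d-1)$ equations, and each of (a), (b), (c) gives ten more. Thus $N=M+2$.

To check regularity, add a bump function supported near a point of the orbit of $\zeta_i$, just before $\Sigma$. This does not change $\Lambda$, the data near the other three points, or $W^s_\Sigma$, $b^s$ and $S^s$ near $\zeta_i$.

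To first order, the bump moves $W^u_\Sigma$ near $\zeta_i$ by the flow of a Hamiltonian $g$ on $\Sigma$, and a moved point keeps its $b^u$. Here $g$ is the integral along orbits of the variation of $\mathsf H$, so its 1-jet at $\zeta_i$ is arbitrary. By choosing $dg$ we move $\zeta_i$ in any direction. When $dg=0$, the point stays fixed and $S^u$ changes by $-g(\zeta_i)$.

So the $d-1$ membership equations, the point $b^s_i$ and the action $\mathcal A_i$ can be varied independently, with $b_i^u$ fixed. The membership equations can also be varied with $t$ fixed.

The remaining equations involve only $b^u$, or $(b^u,t)$ in type I. These are submersions on $\tilde W^u_\Sigma$. Hence all zeros are regular, and Lemma 2 applies.

*Proof of* (G1). Let $\Omega=dy\wedge d\vartheta$. Each of the following two situations occurs only on a negligible set.

(α) There are a point of minimal period $q$ and a unit vector $v$ there with $DP^qv=v$ and $\Omega(v,D^2P^q(v,v))=0$. These are $4d+1$ equations in $4d-1$ unknowns. They are regular, because a bump composes $P^q$, to first order, with the flow of a Hamiltonian having arbitrary 3-jet.

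(β) A smooth arc lies in both a stable and an unstable manifold of hyperbolic periodic points. On such an arc choose two points of distinct orbits at which some coordinate is rational and has nonzero derivative along the arc. This gives $4d+2$ equations for two points on each manifold, that is, for $4d$ unknowns. They are regular, because bumps move the two unstable points freely.

Exclude (α) and (β), and suppose that an invariant graph $\gamma$ contains a point $p$ of minimal period $q$. The limit directions of chords of $\gamma$ on one side of $p$ form a compact invariant set of rays in an open half-plane. So $DP^q|_{T_pA}$ has a positive eigenvalue.

Suppose this eigenvalue is $1$, with eigenvector $v$. The cubic expression in (α) is odd in $v$ and does not vanish, so $DP^q|_{T_pA}$ is not the identity. It is therefore a shear, and the limit chord directions are $\pm v$.

Put $\ell(p')=\Omega(v,p'-p)$ and $\rho=|p'-p|$. For a suitable sign of $v$, we have $\ell\circ P^q-\ell\ge c\rho^2$ on $\gamma$ near $p$. On each side of $p$, orbits therefore converge to $p$ in the future or in the past. In the first case $\ell<0$, and in the second $\ell>0$.

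The displacement along $v$ is $\beta\ell+O(\rho^2)$, with $\beta\ne0$, and it points away from $p$ exactly when $\ell>0$. So on one side it has the sign opposite to $\beta\ell$. On that side both $\ell$ and the displacement are $O(\rho^2)$. But summing along the half-orbit converging to $p$ gives $|\ell|\ge c\sum\rho_i^2\ge c'\rho$, a contradiction.

Hence all periodic points of $\gamma$ are hyperbolic. An arc between consecutive ones is then an instance of (β). ∎

### 3.4 No invariant circle stops the drift

Assume (G1) and (G2). Let $\gamma\subset\{|J|<3r\}$ be a $P$-invariant Lipschitz graph with suspension $\hat\gamma$. Let $L^{u,s}\subset W^{u,s}_\Sigma$ be the preimages of $\hat\gamma$ under $\pi^{u,s}$.

By (G1) there is a continuous monotone map $\xi:\tilde\gamma\to\mathbb R$ with $\xi(kb)=\xi(b)+\varrho(k)$. Here $\varrho:\mathbb Z^2\to\mathbb R$ is an injective homomorphism with dense image.

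Let $\Theta$ be a primitive of $\lambda$ along $\tilde\gamma$. The form $\lambda$ is closed on $\hat\gamma$, so its periods define a homomorphism $\operatorname{per}:\mathbb Z^2\to\mathbb R$, and
$$\Theta(kb)-\Theta(b)+\sigma_k(b)=\operatorname{per}(k).\tag{3}$$
On $\tilde L^u\cap\tilde L^s$ put $\Delta=\mathcal A+\Theta\circ b^u-\Theta\circ b^s$.

**Lemma 5.** *If $\Delta$ is constant on a continuum $C\subset\tilde L^u\cap\tilde L^s$, then so is $\xi\circ b^u$.*

*Proof.* Suppose first that $D=\xi b^s-\xi b^u$ is not constant on $C$. Choose distinct $k_1,\dots,k_4$ in arithmetic progression, with each $\varrho(k_i)$ interior to $D(C)$. The point $b^s$ lies to the left of $k_ib^u$ somewhere on $C$, and to the right somewhere else. So $b^s=k_ib^u$ at some $\zeta_i\in C$.

Since $D$ is deck invariant, these four points are distinct in $\Gamma$. By (3),
$$\mathcal A_i+\sigma_{k_i}(b_i^u)=\Delta+\operatorname{per}(k_i).$$
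This is (G2)(a), which is excluded. So $D$ is constant.

Now suppose that $\xi b^u(C)$ is a nontrivial interval. Let $K$ be the finite set of deck transformations $k'$ with $k'C\cap C\ne\emptyset$. Choose $k\notin K$ with $\varrho(k)$ small.

The map $\xi$ has only countably many nontrivial fibres. So there are uncountably many $c$ such that $c$ and $c+\varrho(k)$ lie in $\xi b^u(C)$, while the fibres over $c$ and $c+D$ are points. For such a $c$, take $\zeta_1,\zeta_2\in C$ at which $\xi b^u$ equals $c$ and $c+\varrho(k)$. Then $b_2^{u}=kb_1^{u}$ and $b_2^{s}=kb_1^{s}$. By (3), the equality $\Delta(\zeta_1)=\Delta(\zeta_2)$ is the action identity in (G2)(b).

A second value $c'\notin c+\varrho(\mathbb Z^2)$ gives $\zeta_3$ and $\zeta_4$. The four points are distinct in $\Gamma$, contradicting (G2). ∎

**Proposition 6.** *If $\gamma\subset\overline X$, then $\overline X\cap A$ contains a continuum joining $\gamma$ to a point above $\gamma$, and one joining it to a point below.*

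*Proof.* The sets $L^{u,s}$ are graphs $J=J^{u,s}(a,z)$ with small Lipschitz constants. Write their points as $\zeta^{u,s}(a,z)$.

Up to the differential of a function of $(z,w)$, we have $\lambda|_\Sigma=J\,d\varphi-\mathsf H\,dt+w\,dz$. Here and below, the $d\varphi$ term is absent in type II. By (2), this form has the same periods on $L^u$ and $L^s$. So $\Delta$ extends to a periodic $C^{1,1}$ function of $(a,z)$ with
$$d\Delta=\mathsf j\,d\varphi-\mathsf e_0\,dt+\mathsf m_0\,dz ,$$
where $\mathsf j,\mathsf e_0,\mathsf m_0$ are the differences of $J,\mathsf H,w$ between $\zeta^u$ and $\zeta^s$.

Let $\mathsf e_1,\mathsf m_1$ be the differences of $\mathsf H,w$ between $\zeta^u$ and the point of $W^s_\Sigma$ with the same $(a,z,J)$. Interpolate linearly to define $\mathsf e_\tau,\mathsf m_\tau$ for $0\le\tau\le1$. Where $\mathsf j=0$, these do not depend on $\tau$.

Each $\mathsf m_\tau(a,\cdot)$ is a small Lipschitz perturbation of $2z$. It therefore has a unique zero $z_\tau(a)$, which is Lipschitz in $a$ and continuous in $\tau$. If $\mathsf j(a,z_\tau(a))=0$ for one $\tau$, then $z_\tau(a)$ is independent of $\tau$. Put
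$$\bar\Delta(a)=\Delta(a,z_0(a)),\qquad \zeta(a)=\zeta^u(a,z_1(a)),$$
and let $j(a),e(a)$ be the values of $\mathsf j,\mathsf e_1$ at $(a,z_1(a))$. If $\zeta(a)\in\Gamma$, then $b^s\zeta(a)$ is above, on or below $\gamma$ according to the sign of $j(a)$.

**Type II.** Here $\zeta(t)\in\Gamma$ for all $t$. As in the model, the strong unstable fibre through $\zeta(t)$ is transverse to $W^s$. So (1) shows that the curve $b^s\zeta(t)$ projects into $\overline X$.

If $j\equiv0$, then $\Delta$ is constant along $\zeta(t)$, while $\xi b^u$ changes by $\varrho(0,1)\ne0$ over one period. This contradicts Lemma 5.

The sign of $\mathsf j(t,z_\tau(t))$ does not depend on $\tau$, and at $\tau=0$ it is the sign of $-\bar\Delta'(t)$. Since $\bar\Delta$ is periodic, $j$ takes both signs. The curve therefore gives both continua.

**Type I.** Now $\zeta(a)\in\Gamma$ exactly when $e(a)=0$. As in the model, each strong unstable fibre over $\hat\gamma$ has exactly one point in $W^u_\Sigma$ with $\mathsf m_1=0$, and this solution is nondegenerate. So $a\mapsto\pi^u\zeta(a)$ is a homeomorphism $\mathbb T^2\to\hat\gamma$. We use it to transfer the flow to the $a$-plane.

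*Step 1: the field $(j,e)$ has nonzero degree on some disc.* Let $\mathcal M\subset\mathbb R^2$ be the set of minima of $\bar\Delta$. On it $\zeta^u=\zeta^s$.

Suppose that $\mathcal M$ has an unbounded component. A point of that component lies in continua of $\mathcal M$ of arbitrarily large diameter. By Lemma 5, on all of these continua $b^u$ stays in one fibre of $\xi$, which is a point or a wandering interval. Hence $t$ is unbounded on their union.

So, for integers $l$ with $|l|\to\infty$, they contain points with $t=l,\ l+\frac14,\ l+\frac12,\ l+\frac34$. Bring these quadruples into a bounded set by deck transformations. The lengths of the corresponding images of the fibre tend to $0$. A limit quadruple thus satisfies (G2)(c), which is excluded.

So the components of $\mathcal M$ are compact. One of them has a bounded neighbourhood whose boundary misses $\mathcal M$. By (Sard), that neighbourhood contains a closed regular level curve of the $C^{1,1}$ function $\bar\Delta$. The curve bounds a disc $\mathcal D\subset\mathbb R^2$, and $\nabla\bar\Delta$ has winding number $1$ along it.

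The fields $(\mathsf j,\mathsf e_\tau)(a,z_\tau(a))$ all have the same zeros. Hence $(j,e)$ has degree $\pm1$ on $\mathcal D$.

*Step 2: sign changes of $e$ give points of $\overline X$.* Put $Z=\overline{\{e>0\}}\cap\overline{\{e<0\}}$. By (G2)(c), $e$ does not vanish identically on any orbit arc.

Take a small flow box around $a_0\in Z$. The set of its arcs containing a point with $e>0$ is open and nonempty, and the same holds for $e<0$. These two sets cover all the arcs, so by connectedness some arc carries both signs.

Approximate a large disc in the strong unstable fibre at the start of this arc by discs in $O$, using (1), and let these discs flow along the arc. At each time they contain a nearby solution of $\mathsf m_1=0$ in $\Sigma$, which depends continuously on time. The quantity $\mathsf e_1$ changes sign along these solutions, so one of them lies in $O\cap W^s_\Sigma$. Shrinking the box shows that $\pi^s\zeta(a_0)\in\overline X$.

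*Step 3: the continua.* The set $\{e=0\}$ has empty interior. So $\mathbb R^2\setminus Z$ is the disjoint union of the open sets $\mathbb R^2\setminus\overline{\{e<0\}}$ and $\mathbb R^2\setminus\overline{\{e>0\}}$. Let $\tilde e$ equal $\operatorname{dist}(\cdot,Z)$ on the first and $-\operatorname{dist}(\cdot,Z)$ elsewhere.

The linear homotopy from $e$ to $\tilde e$ vanishes only where $e$ does. So $(j,\tilde e)$ has nonzero degree on $\mathcal D$. By Leray–Schauder continuation, the solutions of $(j,\tilde e)=(s,0)$ with $s\ge0$ contain a continuum joining a point with $s=0$ to $\partial\mathcal D$, where $s>0$.

This continuum lies in $Z$. By Step 2, its image under $b^s\zeta$ projects into $\overline X$, and it joins $\gamma$ to a point above $\gamma$. Taking $s\le0$ gives the other continuum. ∎

### 3.5 Proof of Theorem 3(b) and (c)

Suppose that $\overline X\cap A$ contains a $P$-invariant continuum in $|J|<r$ that separates the two ends of $A$. This holds if $O$ reaches a torus in $\mathcal R$. Let $\mathcal C$ be the component of $\overline X\cap A$ containing it.

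If $\mathcal C\subset\{J<2r\}$, apply Birkhoff's theorem to the upper component of $A\setminus\mathcal C$. Its frontier is a $P$-invariant graph $\gamma\subset\mathcal C$ in $|J|<3r$, and no point of $\mathcal C$ lies above $\gamma$. This contradicts Proposition 6.

So $\mathcal C$ reaches $J=2r$, and likewise $J=-2r$. It therefore meets every torus in $\mathcal R$, and by minimality $\overline X$ contains them all. This proves (b).

For (c), suppose that $O$ reaches a torus in one neighbourhood. By (a) and (b) it reaches one in $|J|<r/2$. Place $\Sigma$ on the heteroclinic orbit, and use the stable manifold of the other cylinder. As in type II, we get a closed curve $\zeta(t)$ whose stable base points lie in the set $\overline X$ of the other cylinder.

The curve $b^s\zeta(\mathbb R)\subset\tilde A$ is invariant under the lift of $P$. It is unbounded, because the lift of $\Phi$ advances $\varphi$ by an amount bounded away from zero. The closure of its projection is thus an invariant continuum in $|J|<r$ that separates the ends. The argument for (b) applies to it. ∎

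## 4. Mechanical systems

In this section $G=\frac12|Y|^2-U(X)$ on a flat torus.

### 4.1 Transverse homoclinic orbits

Call an equilibrium or periodic orbit $c$ of energy $E$ *calibrated* if $E+U>0$ off $c$ and there is a closed $C^1$ form $dS$ such that
$$\Xi:=E+U-\tfrac12|dS|^2\ge0,$$
with $c$ the only complete orbit of $\nabla S$ in $\{\Xi=0\}$. A unique nondegenerate minimum of $U$ is a hyperbolic calibrated equilibrium, with $S=0$. We consider periodic orbits only in dimension at least $2$.

**Lemma 7.** *Let $G_{\tau,f}$ depend on a real parameter $\tau$ and on $f$ in an open subset of a separable Fréchet space. Assume the following.*

- *The metric and the potential are $C^{10}$ in $(X,\tau)$.*
- *The potential depends continuously and affinely on $f$, and for each $\tau$ its variations are $C^{10}$-dense.*
- *There is a continuous family of hyperbolic calibrated orbits $c_{\tau,f}$, which are either equilibria or periodic orbits of energy $\tau$.*

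*Then, for a residual set of $f$, every $c_{\tau,f}$ has a transverse homoclinic orbit.*

*Proof.* The Lagrangian
$$\mathcal L=\tfrac12|\dot X-\nabla S|^2+\Xi=\tfrac12|\dot X|^2+U+E-dS(\dot X)$$
is nonnegative. So its Aubry set on any finite cover is the preimage of $c$. Take a double cover in which $c$ has two lifts. By (CP), some orbit joins them and minimizes $\int\mathcal L$ among curves with the same asymptotics. It projects to a homoclinic orbit. In dimension one there is nothing more to prove.

This orbit is a non-closed geodesic of the Jacobi metric, so it meets itself and $c$ at only countably many points. By convexity, the times at which $TW^u$ or $TW^s$ meets the vertical are isolated. Choose a point of the orbit that avoids all these exceptions.

Near it, $W^{u,s}$ are graphs of forms $dS^{u,s}$. Let $\Psi$ be the restriction of $S^u-S^s$ to a transversal of dimension $m$. Up to a constant, $\Psi$ is the action of the broken orbit through the given point. So it has a local minimum on our orbit, and the orbit is transverse if this minimum is nondegenerate.

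At a degenerate minimum $z$ there is a unit vector $v$ with
$$d\Psi=0,\qquad d^2\Psi\,v=0,\qquad d^3\Psi(v,v,v)=0 .$$
These are $2m+1$ equations in the $2m$ unknowns $(\tau,z,v)$. A bump in the potential just before the transversal changes $S^u$, to first order, by its integral along orbits, and leaves $S^s$ unchanged. So the 3-jet of $\Psi$ varies freely. Countably many such local systems cover all cases, and Lemma 2 applies. ∎

### 4.2 Joining two directions across a resonance

Let $\mathbb L\subset\mathbb R^d$ be a lattice, and let $q$ be a linear form with $q(\mathbb L)=\mathbb Z$. Let $u$ be a trigonometric polynomial of period $1$ with a unique nondegenerate minimum. Let $v_1\ne v_2$ be vectors of $\mathbb L$ with $q(v_i)=\pm1$.

**Proposition 8.** *There is an $\mathbb L$-periodic trigonometric polynomial $V$ with the following properties. Its average along each $v_i$ has a unique nondegenerate minimum on the quotient torus. For every small $\delta>0$ there is $E_0$ such that, for all $U$ that are $C^{10}$-close to $u(q)+\delta V$:*

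1. *For $E\ge E_0$ and $i=1,2$, there is a hyperbolic calibrated periodic orbit $c^i_E$ of class $v_i$. It is continuous in $(E,U)$, and its period has nonzero derivative in $E$.*
2. *The orbits $c^1_{E_0}$ and $c^2_{E_0}$ are joined in both directions by transverse heteroclinic orbits.*
3. *As $E\to\infty$, the curve $c^i_E$ tends to the closed line that minimizes the average of $U$ along $v_i$. Its velocity differs by $o(1)$ from a constant positive multiple of $v_i$.*

*Proof.* After a rescaling and a translation, $X=(q,x)$ are Euclidean coordinates, and we may assume $\min u=u(0)=0$. Write $v_i=\pm(1,\beta_i)$ and $\mathbb L'=\mathbb L\cap\{q=0\}$.

Put $s=E/(1+E)$ and $\kappa=(1-s)\delta$, and divide the momenta by $\sqrt{1+E}$. In the new momenta $(p,y)$, the energy level is
$$\tfrac12p^2=e+(1-s)u(q)+\kappa V,\qquad e:=s-\tfrac12|y|^2 .$$
We include the limiting values $s=0$ and $s=1$. Put
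$$p_0=\sqrt{2e+2(1-s)u},\qquad \tau=\int_{1/2}^q\frac{dq}{p_0},\qquad T=\int_0^1\frac{dq}{p_0}.$$

For $s>0$, the map $y\mapsto Ty$ is a diffeomorphism from the ball $\{e>0\}$ onto $\mathbb R^{d-1}$, with derivative at least $T\cdot\mathrm{Id}$. Its inverse $y_s(D)$ is therefore uniformly bounded in $C^1$, and tends to $0$ in $C^1$ as $s\to0$.

We have $T\ge c\,(1-\frac12|y|^2)^{-1/2}$. So for $|D|\le\max|\beta_i|+1$, the points $y_s(D)$ lie in the interior of a region $e+1-s\ge c_0>0$, to which we restrict. Put $\sigma(q)=c_1\sin^2\pi q$. If $c_1$ is small, then $p_0^2\ge\sigma$ whenever $e\ge-\sigma/2$.

**Step 1: the crossing map and the choice of $V$.** We take $V=\sin^{2m}(\pi q)V_1$. In the strip $0<q<1$, with $p>0$, use $q$ as time. The Hamiltonian is then $-p$. The substitution $x=\xi+\tau y$ removes the unperturbed motion and leaves the Hamiltonian
$$p_0-p=-\frac{2\kappa V(q,\xi+\tau y)}{p+p_0}.$$

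Multiply it by a function of $e/\sigma$ equal to $1$ on $[-\frac14,\infty)$ and to $0$ on $(-\infty,-\frac12]$. Each derivative in $(\xi,y,s)$ costs a bounded power of $1/\sigma$. So its derivatives up to order $5$ are $O(\kappa\sigma^{m-C})$, where $C$ is an absolute constant. Fix $m$ large enough to absorb all such powers below.

The flow from $q=0$ to $q=1$ is then a map $K_s:(\xi,y)\mapsto(\xi',y')$, defined for both signs of $e$ and continuous in $s$. Uniformly in $C^2$,
$$\xi'=\xi+O(\kappa),\qquad y'=y+\kappa\nabla_\xi M+O(\kappa^2),$$
where, for $e\ge0$,
$$M=\int_0^1V(q,\xi+\tau y)\,\frac{dq}{p_0}.$$

Between $q$ and the nearer end of the strip, $e$ changes by $O(\kappa\sigma^{m-C})$. So for small $\delta$, an orbit with $e\ge0$ at $q=0$ does not feel the cutoff on $q\le\frac34$. The symmetric statement holds from $q=1$.

Let $W(x)$ be smooth and $\mathbb L'$-periodic, with a unique nondegenerate minimum. Let $V^0=\psi(q)W(x)$ on the strip, extended by $\mathbb L$, where $\psi$ is a narrow bump of integral $1$ at $q=\frac12$. For this potential, $p_0(\frac12)M$ is $C^2$-close to $W$, uniformly on the compact set of $(s,y)$ with $e\ge0$.

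Take for $V_1$ a trigonometric polynomial that is $C^2$-close to $V^0/\sin^{2m}\pi q$. Then $M$ has a unique nondegenerate minimum modulo $\mathbb L'$ for all these $(s,y)$. At $s=1$ and $y=y_1(\beta_i)$, the function $M$ is a positive multiple of the average of $V$ along $v_i$. This proves the claim about averages.

**Step 2: the periodic orbits.** By time reversal we may assume $v_i=(1,\beta)$. Fix $(s,y)$ with $e>0$.

By Step 1, the orbits that leave $q=0$ with momentum $y$ form the graph of a closed form $dS^-$ over $0\le q\le\frac34$. Those that arrive at $q=1$ with momentum $y$ form the graph of a closed form $dS^+$ over $\frac14\le q\le1$. The difference $\mathcal M=S^--S^+$ is $\mathbb L'$-periodic. On $q=\frac12$,
$$\nabla_x\mathcal M=\kappa\nabla M+O(\kappa^2)\quad\text{in }C^1\text{ with respect to }(x,y).$$

So on this slice $\mathcal M$ has a unique nondegenerate minimum, which we normalize to be $0$. Moreover, $\mathcal M$ is constant along $\nabla S^-+\nabla S^+$. Hence $0\le\mathcal M=O(\kappa)$ on $\frac14\le q\le\frac34$. It vanishes, nondegenerately, along just one orbit, which is common to the two graphs.

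That orbit has momentum $y$ at both ends of the strip. Its displacement in $x$ is $Ty+O(\kappa)$, with the error estimated in $C^1$. Substituting $y=y_s(D)$, we solve $D+O(\kappa)=\beta$ by contraction. This gives a periodic orbit $c^i_E$ for every $E>0$, under a smallness condition on $\delta$ that does not depend on $E$.

Let $\psi_1(q)$ increase from $0$ to $1$ inside $[\frac14,\frac34]$, and put $S=(1-\psi_1)S^-+\psi_1S^+$. The form $dS$ extends periodically, since the Cauchy data agree at integer values of $q$. We have
$$dS=(1-\psi_1)\,dS^-+\psi_1\,dS^+-\psi_1'\mathcal M\,dq .$$

The convex combination lies in the energy ball, and its $dq$-component is bounded below on $[\frac14,\frac34]$. Since $\mathcal M=O(\kappa)$, we obtain $\Xi\ge c\,\psi_1'\mathcal M$. Also $\partial_qS>0$ everywhere, so every orbit of $\nabla S$ crosses the set where $\psi_1'>0$. Thus $c^i_E$ is calibrated.

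To prove hyperbolicity, use the momentum $Z=Y-\nabla S$. Then $G-E=\frac12|Z|^2+Z\cdot\nabla S-\Xi$. Complex solutions of the linearized equation along the orbit satisfy
$$\tfrac d{dt}\operatorname{Re}(\delta X\cdot\overline{\delta Z})=|\delta Z|^2+\Xi''\delta X\cdot\overline{\delta X}\ge0 .$$

On vectors tangent to the energy level, $\operatorname{Re}(\delta X\cdot\overline{\delta Z})$ is unchanged by adding the flow direction. It is therefore periodic for an eigenvector of the return map whose eigenvalue has modulus one. This forces $\delta Z=0$ and $\Xi''\delta X=0$, so the vector is the flow direction. Hence there is no such eigenvalue.

Since $\sqrt{2(E+U)}\,|\dot X|\ge dS(\dot X)$, the Jacobi length $\ell(E)$ of $c^i_E$ is minimal in its class. So
$$\ell(E')\le\int_{c^i_E}\sqrt{2(E'+U)}\,|dX|,$$
with equality at $E'=E$. Thus $\ell'$ is the period and $\ell''<0$.

Assertion 3 follows by letting $s\to1$. For the velocity, note that the force is bounded and the period is $O(E^{-1/2})$.

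On a compact range $s_0\le s\le1$, the momentum $p$ is bounded below on all the orbits used. The construction, written in terms of $\mathcal M/\kappa$, involves only open conditions. So on this range it survives any $C^{10}$-small change of $V$. This gives assertions 1 and 3 for any fixed $E_0>0$.

**Step 3: the heteroclinic orbits.** Fix $\delta$ and let $s\to0$. We relate the exit data $(\xi',y')$ of one crossing to the entrance data $(\xi^+,y^+)$ of the next.

If $e>0$ at the exit, the orbit passes into the next strip, and $y'=y^+=y_s(\xi^+-\xi')$.

If $e<0$, the orbit turns back. For $\kappa=0$ we would have $(\xi^+,y^+)=(\xi'+T_-y',y')$, where $T_-$ is the return time to $q=\frac12$. As $e\to0^-$, we have $T_-\asymp\log(1/|e|)$ and $\partial_eT_-\asymp1/|e|$.

Let $D$ range over a compact set not containing $0$. The equation $T_-y'=D$ amounts to $s=e+|D|^2/(2T_-^2)$, which has a unique small solution $e<0$. At this solution the derivative of $y'\mapsto T_-y'$ has eigenvalue $T_--|D|^2\partial_eT_-/T_-^2$ in the direction of $y'$, and eigenvalue $T_-$ in the orthogonal directions. Both tend to infinity in modulus. So $y'\to0$ in $C^1$ as a function of $D$.

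For $\kappa\ne0$, the cutoff is not felt before the section $\sigma=8|e|$. The true orbit returns to this section in bounded time, staying within $O(|e|^{1/2})$ of the end of the strip. Both this return map and the remaining part of the cut-off flow differ from the unperturbed ones by $O(|e|^{m-C})$ in $C^1$. Passing to the variables $(\xi,y)$ costs a fixed power of $1/|e|$. So the error is $o(1)$ in $C^1$.

In both cases, therefore, *$y'$ and $y^+$ are functions of $(\xi',\xi^+)$ that tend to $0$ in $C^1$*. For a turn we require $\xi^+-\xi'$ to stay near a nonzero vector.

Near the minimum of $M$, the map $K_0$ has a point $(\xi_*,0)$ with $y'=0$, at which $(y,y')$ are local coordinates. By periodicity and reversibility, this attaches an upward and a downward crossing to each point of $\mathbb L$. If $q(v_1)=q(v_2)$, take the itinerary
$$\dots,-2v_1,\,-v_1,\,0,\,v_2,\,2v_2,\dots$$
Otherwise choose $0\ne l\in\mathbb L'$ and take
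$$\dots,-v_1,\,0,\,l,\,l+v_2,\dots,$$
with a turn between $0$ and $l$.

In the coordinates $(y_j,y_j')_{j\in\mathbb Z}$, the matching relations form a fixed point equation on a ball of $\ell^\infty$. The map in this equation is $o(1)$ in $C^1$. So for small $s$ there is a unique solution, and the linearized equation has no nonzero bounded solution.

By uniqueness, the periodic itineraries give $c^1_E$ and $c^2_E$, and the limits of shifts of our solution are these two orbits. So the solution is a heteroclinic orbit. It is transverse, since a tangency would give a bounded linearized solution.

Exchanging the indices gives the other direction. Choose $E_0$ small. Assertion 2 then holds, and it is open in $U$. ∎

## 5. Proofs of Theorems A and B

Write $f=\sum f_k(I)e^{2\pi ik\cdot\theta}$. For a rational subspace $\Pi$, let $[f]_\Pi$ be the sum of the terms with $k\in\Pi^\perp$. If $\omega(I)\in\Pi$, the *averaged system* is
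$$G_{I,\Pi}=\tfrac12h''(I)Y\cdot Y+[f]_\Pi(\theta,I),\qquad\theta\in\mathbb R^n/(\Pi+\mathbb Z^n),\quad Y\in\Pi^\perp .$$
Its potential is $U=-[f]_\Pi$.

### 5.1 Charts and edges

**Lemma 9.** *Let $\dim\Pi$ be $1$ or $2$. Let $I^\nu\to I^*$ in $\mathcal S$ with $\omega(I^\nu)\in\Pi$, let $f^\nu\to f$, and let $\varepsilon_\nu=\mu_\nu^2\to0$. Suppose that for every integer vector $k\notin\Pi^\perp$, either $f_k(I^*)=0$ or $|k\cdot\omega(I^\nu)|/\mu_\nu\to\infty$.*

*Then $\varepsilon_\nu f^\nu$ has charts centred at $I^\nu$, with $\chi_\nu\to0$ and size tending to $0$. Up to a positive factor, their $G$ is $\frac12h''(I^*)Y\cdot Y+[f]_\Pi(\theta,I^*)$, with $Y\in\omega(I^*)^\perp$.*

*Proof.* Choose integer coordinates in which $\Pi$ is the last axis, or the plane of the first and last axes. Arrange that $|\omega_1|<\omega_n$ at $I^*$. Solving for $I_n$ and putting $\bar I=\bar I^\nu+\mu_\nu y$ gives
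$$\mathsf H=\alpha_\nu y_1+\mu_\nu\big(G+\tilde f+o(1)\big)\quad\text{in }C^{15}_{\rm loc}.$$
Here $\alpha_\nu=(\omega_1/\omega_n)(I^\nu)$, and $\tilde f=(f-[f]_\Pi)/\omega_n$ is evaluated at $I^*$.

Let $\tilde f^{(l)}$ be the Fejér sums of $\tilde f$, and solve
$$(\partial_t+\alpha_\nu\partial_{\vartheta_1})\chi_\nu=-\mu_\nu\tilde f^{(l)}.$$
By hypothesis, $\chi_\nu\to0$ for each fixed $l$. The substitution $y\mapsto y+\partial_\vartheta\chi_\nu$ removes $\tilde f^{(l)}$. Now let $l\to\infty$ slowly. ∎

Where $h''$ is nondegenerate on $\omega^\perp$, the map $\omega/|\omega|$ is a local diffeomorphism from $\mathcal S$ to the sphere. A *segment* is a compact arc that this map sends diffeomorphically onto a short arc of a great circle. An *edge* is a segment whose plane $\Pi$ is rational, with $h''$ nondegenerate on $\Pi^\perp$. Each end of an edge may or may not be declared a *vertex*.

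We call $f$ *adapted* to an edge if:

- along the edge, $G_{I,\Pi}$ has a continuous family of hyperbolic equilibria $x(I)$, each with a transverse homoclinic orbit;
- $f_k(I)=0$ whenever $I$ is a non-vertex point of the edge, $k\notin\Pi^\perp$ and $k\cdot\omega(I)=0$.

Put
$$\mathcal R(I,\rho)=\{(\theta,I'):\operatorname{dist}(\theta\bmod\Pi,\,x(I))<\rho,\ |I'-I|<\rho\sqrt\varepsilon\}.$$

**Lemma 10.** *Let $f$ be adapted to an edge. There are $\rho,L,\varepsilon_0>0$, a neighbourhood $\mathcal N$ of $f$ and a negligible set such that the following holds for $f'\in\mathcal N$ and $\varepsilon<\varepsilon_0$.*

*For each $I$ on the edge at distance at least $L\sqrt\varepsilon$ from its vertices, $\mathcal R(I,\rho)$ contains uncountably many tori of $h+\varepsilon f'$. The union of these sets is transitive unless $\varepsilon f'$ lies in the negligible set.*

*Proof.* Take any sequence along which $\varepsilon\to0$, $f'\to f$, and the distance from $I$ to the vertices, divided by $\sqrt\varepsilon$, tends to infinity. Pass to a subsequence along which $I$ converges. For $k\notin\Pi^\perp$, the zeros of $k\cdot\omega$ on the edge are simple. So Lemma 9 applies and gives a type I model.

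If also $\rho\to0$, then $\mathcal R(I,4\rho)$ eventually lies in the neighbourhood of Theorem 3(b), in a chart where that theorem applies. Arguing by contradiction, there are fixed $\rho,L,\varepsilon_0,\mathcal N$ for which this always holds. The same chart serves for $\mathcal R(I,3\rho)$ at all nearby $(\varepsilon,f',I)$. So countably many charts suffice, and all the sets $\mathcal R(I,3\rho)$ are transitive outside a single negligible set.

Now keep $\rho$ fixed. The same argument, with Theorem 3(a), gives uncountably many tori in each $\mathcal R(I,\rho)$, after adjusting $L$, $\varepsilon_0$ and $\mathcal N$.

Finally, take points along the edge at spacing at most $\rho\sqrt\varepsilon$. Consecutive sets $\mathcal R(I,3\rho)$ share uncountably many tori, and together they contain all the sets $\mathcal R(I,\rho)$. ∎

### 5.2 Proof of Theorem B

Let $f^0\in\mathcal F$ have finitely many harmonics. Near the given point choose $I$ and a rational plane $\Pi\ni\omega(I)$ such that $h''$ is nondegenerate on $\Pi^\perp$ and no nonzero harmonic of $f^0$ is resonant at $I$. These are open dense conditions.

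In suitable real coordinates the kinetic energy of $G_{I,\Pi}$ is $\frac12\sum\epsilon_iY_i^2$, with $\epsilon_i=\pm1$. Choose a smooth potential equal near the origin to $\frac12\sum\epsilon_ix_i^2-\epsilon_1Cx_1^3$, with $C$ large. The origin is hyperbolic, and the small homoclinic loop in the first factor is transverse.

These properties persist for an approximating trigonometric polynomial $g$, and along a short edge through $I$. They are unchanged when $g$ is multiplied by $\delta>0$. So $f^0-\delta g$ is adapted to this edge, which has no vertices.

Apply Lemmas 10 and 1 to small balls around the two ends of the edge. They give the conclusion for a residual subset of a neighbourhood of $f^0-\delta g$. Such functions are dense in $\mathcal F$, so the conclusion holds on a residual set. ∎

### 5.3 Proof of Theorem A

Fix $B_1,\dots,B_m$, and let $f^0\in\mathcal F$ have finitely many harmonics. Call the hyperplanes $k^\perp$ of its nonzero harmonics *strong*.

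**Step 1: the path.** Since $\mathcal S$ is connected and has dimension at least $2$, there is a simple path of segments meeting every $B_j$. By general position we may assume that:

- consecutive segments have different planes;
- the frequencies at the corners and ends lie in no strong hyperplane;
- the path crosses the strong hyperplanes transversally, one at a time.

These conditions are open. We now approximate the planes successively by rational ones.

Given a rational plane $\Pi_j$, choose a rational three-space that contains it and nearly contains the next plane. Take integer coordinates on this three-space in which $\Pi_j=\{x_3=0\}$. The planes $ax_1+bx_2+cx_3=0$ with integer coefficients and $\gcd(a,b)=1$ are dense. Choose $\Pi_{j+1}$ among them. It contains an integer vector with $x_3=1$, so the lattices of $\Pi_j$ and $\Pi_{j+1}$ generate the lattice of the three-space.

The vertices of the path are its corners and its crossings of strong hyperplanes. They divide it into edges. At a vertex the line $\mathbb R\omega$ is rational. Let $\mathbb L$ be the image of $\mathbb Z^n$ in $\mathbb R^n/\mathbb R\omega$. The two edges leave the vertex in the directions of primitive vectors $v_1,v_2\in\mathbb L$.

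**Step 2: potentials at the vertices.** We assign a trigonometric polynomial $V_I$ to each vertex $I$.

At a corner, $v_1$ and $v_2$ are part of a basis of $\mathbb L$. Choose $q$ with $q(v_1)=q(v_2)=1$, and apply Proposition 8 with $u=1-\cos2\pi q$. Put $V_I=u+\delta_1V$ for a fixed small $\delta_1$, and put $\mathbb L^+=\mathbb L$.

At a crossing of $k^\perp$, with $k$ primitive, we have $v_2=-v_1$. Take $q=k$. The averaged potential of $f^0$ is a function $u(q)$. After a small change of $f^0$, by harmonics that are multiples of $k$, it has a unique nondegenerate minimum. Apply Proposition 8 to the lattice
$$\mathbb L^+=\mathbb L+\mathbb Z\,v_1/q(v_1)$$
and the vectors $\pm v_1/q(v_1)$. Put $V_I=V$.

The deck group of $\mathbb R^d/\mathbb L\to\mathbb R^d/\mathbb L^+$ is generated by the class of $c^i_E$. So each $c^i_E$ lifts to a single orbit, and its transverse homoclinic and heteroclinic orbits lift too. The two tori have the same quotient by the direction $v_1$.

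**Step 3: one small perturbation.** Along each edge choose a continuous family of trigonometric polynomials of bounded degree on $\mathbb R^n/(\Pi+\mathbb Z^n)$, each with a unique nondegenerate minimum. At a vertex $I$, require it to equal the average of $V_I$. Such a family is obtained by translating one minimum to the other and then taking convex combinations.

For $k\ne0$, let $Z_k$ be the finite set of points of the path at which $k\cdot\omega=0$ and one of the following holds:

- the point is not a vertex, and $k$ is not orthogonal to the plane of its edge;
- the point is a vertex, and $k(\mathbb L^+)\not\subset\mathbb Z$.

The set $Z_k$ misses every edge whose plane is orthogonal to $k$. The closed subspace
$$\mathcal F'=\{f\in\mathcal F: f_k=0\text{ on }Z_k\text{ for all }k\ne0\}$$
contains $f^0$.

Our choices prescribe finitely many Fourier coefficients, each as a continuous function on a union of edges and vertices. These prescriptions are compatible with each other and with vanishing on $Z_k$. By Weierstrass approximation with interpolation, there is $g\in\mathcal F'$ with polynomial coefficients which realizes them exactly at the vertices and as closely as we wish along the edges.

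Put $f^1=f^0-\delta g$, with $\delta$ small. Its averaged potentials are as follows.

- Along each edge, the potential has a unique nondegenerate minimum.
- At a crossing, it is $u+\delta V$.
- At a corner, it is $\delta V_I$ plus a constant, which is equivalent to $V_I$ by rescaling.

So for all $f\in\mathcal F'$ near $f^1$, Proposition 8 applies at every vertex, and every edge carries hyperbolic calibrated equilibria.

Apply Lemma 7, in the space $\mathcal F'$, to each edge and to each family $c^i_E$ on $\mathbb R^d/\mathbb L^+$. The variations of the potential are dense, because a polynomial can vanish on $Z_k$ without vanishing at a given point outside $Z_k$.

We obtain $f$, arbitrarily close to $f^0$, which is adapted to every edge, and for which every $c_E^i$ with $E\ge E_0$ has a transverse homoclinic orbit.

**Step 4: linking.** Apply Lemma 10 to every edge.

Fix a vertex $I^*$. By Lemma 9 with $\Pi=\mathbb R\omega(I^*)$, there are charts for its averaged system. Their size is as small as we wish when $\varepsilon$ is small and $f'$ is near $f$.

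The tangent ray of the $i$-th edge at $I^*$ consists of the momenta $Y$ whose velocity is a positive multiple of $v_i$. Choose $E_1$ large. By Proposition 8(3), for all small $\varepsilon$, a fixed neighbourhood of $c^i_{E_1}\times\mathbb T$ lies in a set $\mathcal R(I,\rho)$. Here $I=I^*+\sqrt\varepsilon\,Y+O(\varepsilon)$ is a point of the $i$-th edge, with $|Y|>2L$.

Each $c^i_E$ with $E_0\le E\le E_1$ is a type II model. Cover each of these two compact families by finitely many neighbourhoods from Theorem 3(b), using Theorem 3(c) at $E_0$. Consecutive neighbourhoods contain a common model torus, so by Theorem 3(a) they share uncountably many tori. For the same reason, the neighbourhoods at $E_1$ share uncountably many tori with the sets from Lemma 10.

Doing this at every vertex, we obtain $\varepsilon_0>0$ and a neighbourhood $\mathcal N$ of $f$ with the following property. For $f'\in\mathcal N$ and $\varepsilon<\varepsilon_0$, the union of all these sets contains uncountably many tori over each $B_j$. It is transitive unless $\varepsilon f'$ lies in one negligible set. By Lemma 1:

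> $(*)$ For a residual set of $f'\in\mathcal N$ and every $0<\varepsilon<\varepsilon_0$, the system $h+\varepsilon f'$ has the required orbit.

Let $\mathcal V$ be the set of $f\in\mathcal F$ for which $(*)$ holds with some neighbourhood $\mathcal N$ and some $\varepsilon_0\le1$. This set is open, and we have shown that it is dense. Taking all finite lists $B_1,\dots,B_m$ from a countable basis gives part 1.

For part 2, let $\varepsilon_0(f)$ be the supremum of the possible values of $\varepsilon_0$. It is lower semicontinuous. Density follows from $(*)$, and the existence of the orbit is an open condition on the perturbation. ∎
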